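\documentclass[12pt]{amsart}

\usepackage{amssymb, amsthm, mathtools}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}
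\title{Manin's Conjecture for Varieties with a Dense Unipotent Orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant, for every smooth projective variety over a number field on which a unipotent group acts with a dense orbit. We also prove the Batyrev--Manin asymptotic for every big line bundle, and there the variety may be singular. This covers all one-sided equivariant compactifications of unipotent groups and all Schubert varieties. The earlier general theorem, due to Shalika and Tschinkel, requires the group to act on both sides.

The proof uses an analogue of the root-by-root decomposition of a $p$-adic unipotent group that McNamara and Naprienko used for Whittaker functions. It turns integrals over cells into averages along polynomial orbits in a nilmanifold, where a theorem of Green and Tao applies.
\end{abstract}

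\maketitle
\tableofcontents

\section{Introduction}

Take a smooth projective variety $X$ over a number field $F$ and a height $H$ attached to a big line bundle $L$. For an open subset $Y\subset X$ put
\[
N(Y,H,B)=\#\{y\in Y(F)\mid H(y)\le B\}.
\]
The conjectures of Manin and Batyrev--Manin \cite{FMT89,BM90} concern varieties close to Fano. They predict, for suitable $Y$, that
\begin{equation}\label{eq:manin}
N(Y,H,B)\sim c\,B^{a(L)}(\log B)^{b(L)-1},\qquad B\to\infty .
\end{equation}
Here $a(L)$ is the least number $a$ for which $aL+K_X$ lies in the closed effective cone, and $b(L)$ is the codimension of the smallest face containing this class. For $L=-K_X$ these numbers are $1$ and the rank of $\Pic X$, and Peyre \cite{Pey95} predicted $c$. The prediction \eqref{eq:manin} can fail in general, but it has been proved for several large classes of varieties with a group action.

Flag varieties came first. Franke, Manin, and Tschinkel \cite{FMT89} identified their height zeta functions with Eisenstein series. Toric varieties were treated by Batyrev and Tschinkel \cite{BT98a}. Wonderful compactifications of semisimple groups were treated in \cite{STT07,GMO08}, and some homogeneous spaces of these groups in \cite{GO11}.

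For unipotent groups, Chambert-Loir and Tschinkel \cite{CLT02} proved \eqref{eq:manin} for equivariant compactifications of vector groups. Shalika and Tschinkel then handled the Heisenberg group \cite{ST04} and arbitrary unipotent groups \cite{ST16}. They assume that the compactification is \emph{bi-equivariant}: both left and right translations extend to it.

One-sided compactifications are much more common. A flag variety is a one-sided compactification of a maximal unipotent subgroup. Schubert varieties and their Bott--Samelson resolutions are of the same kind, and so are their blow-ups along invariant centers. The one-sided problem was studied for the solvable group $ax+b$ by Tanimoto and Tschinkel \cite{TT12} and by Wang \cite{Wan23}. Thunder \cite{Thu08} gave growth estimates, and some asymptotics, for Schubert varieties in Grassmannians. As far as we know, the one-sided problem was open for non-commutative unipotent groups, starting with the Heisenberg group.

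\begin{table}[ht]
\begin{tabular}{ll}
Variety & Asymptotic formula\\
\hline
Flag variety & \cite{FMT89}, \cite{Pey95}\\
Compactification of a vector group & \cite{CLT02}\\
Two-sided compactification of the Heisenberg group & \cite{ST04}\\
Two-sided compactification of a unipotent group & \cite{ST16}\\
One-sided compactification of a unipotent group & this paper\\
Compactification of any unipotent orbit & this paper\\
&
\end{tabular}
\caption{Rational points on varieties with a dense unipotent orbit}
\end{table}

The spectral method uses the two-sided action in an essential way. Local heights are then bi-invariant under compact open subgroups, and each automorphic representation contributes an Euler product. With an action on one side, this factorization is lost.

Our goal is to remove the two-sided hypothesis. Our method has an analogue in the theory of $p$-adic Whittaker functions. McNamara \cite{McN11} computes the Iwasawa decomposition of a unipotent element one root at a time, moving the integral part of each coordinate into the compact subgroup. Naprienko \cite{Nap21} refines this to an Iwahori decomposition, which also records residue classes. The unipotent group breaks into cells with unit coordinates, and the integral of a character over a cell reduces to Gauss sums in one variable. The compact subgroup acts on one side only in this procedure, as it does in our problem. We have no ambient reductive group, so the theorems of these papers do not apply. Our steps are as follows.

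\begin{enumerate}
\item Cut the $p$-adic points of the open orbit into cells on which the height is constant.
\item On the simplest nontrivial cells, move integral parts into the compact subgroup one coordinate at a time. What remains is a polynomial of bounded degree in one unit variable.
\item Average an automorphic function over this variable. The theorem of Green and Tao \cite{GT12} on polynomial orbits takes the place of the Gauss sum.
\item Show that most adelic points of bounded height lie in such cells at enough places, and compare the number of rational points with a volume.
\end{enumerate}

Section~\ref{sec:decomposition} contains the first two steps, Section~\ref{sec:orbits} the third, and Section~\ref{sec:counting} the last. Three ingredients of the last step are known. The passage from equidistribution to counting goes back to \cite{DRS93,EM93} and was used adelically in \cite{GMO08,GO11}. The volume calculation is that of \cite{CLT02,CLT10}. The use of a fibration for general line bundles was proposed in \cite{BT98b}.

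We now state the results. Let $U$ be a unipotent group over $F$, let $M\subsetneq U$ be a closed $F$-subgroup, and let $Y=M\backslash U$. A \emph{compactification} of $Y$ is a projective variety with a right action of $U$ that contains $Y$ as a dense open orbit.

\begin{theorem*}[Theorem \ref{thm:peyre}]
Let $X_0$ be a smooth compactification of $Y$, and let $H$ be the height of any adelic metric on $-K_{X_0}$. Then
\[
N(Y,H,B)\sim c_{\mathrm{Peyre}}\,B(\log B)^{\operatorname{rk}\Pic X_0-1}.
\]
\end{theorem*}

For comparison, here is the closest earlier result.

\begin{theorem*}[Shalika--Tschinkel \cite{ST16}]
The same formula holds for smooth adelic metrics when $M=1$, left translations also extend to $X_0$, and the boundary is a strict normal crossings divisor with geometrically irreducible components.
\end{theorem*}

On a singular variety, $a(L)$ and $b(L)$ are defined on a resolution.

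\begin{theorem*}[Theorem \ref{thm:general}]
Let $X_0$ be any compactification of $Y$, and let $H$ be the height of an adelically metrized big line bundle $L$ on $X_0$. Then \eqref{eq:manin} holds with some $c>0$.
\end{theorem*}

In Section~\ref{sec:examples} we apply this to Schubert varieties of every type, where $a(L)$ and $b(L)$ can be read from the root system. Notation and standard facts are collected in Appendix~\ref{sec:appendix}.

\begin{remark}
We obtain main terms only. Unlike the spectral method, our argument gives no meromorphic continuation of the height zeta function and no error term.
\end{remark}

\section{Explicit Polar Decomposition}\label{sec:decomposition}

We use the following notation from Appendix~\ref{sec:appendix}. The group $U$ has coordinates $u=e_1(x_1)\cdots e_r(x_r)$ and normal subgroups $U_i$. The orbit $Y$ has dimension $n$, base point $y_0$, and a section $\iota\colon Y\to U$. We fix a model $X$ with boundary components $D_\alpha$, $\alpha\in I$. The invariant volume form has a pole of order $\kappa_\alpha$ along $D_\alpha$, and $H=\prod_vH_v$ is a height of type $(\lambda_\alpha)$.

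In this section $v$ is a good place, and $\OO,\p,\varpi,q$ refer to $F_v$. We write $\OO((t))=\OO[[t]][t^{-1}]$.

\begin{definition}
A \emph{polar polynomial} of degree at most $d$ is an expression
\[
P(T)=e_1(P_1(T))\cdots e_r(P_r(T)),\qquad P_i\in T\OO[T],\quad \deg P_i\le d .
\]
\end{definition}

The next statement is the Birkhoff factorization for a unipotent group. We need it with a uniform degree bound, and we prove it in the manner of \cite[Section 4]{McN11} and \cite[Section 2]{Nap21}.

\begin{proposition}\label{prop:polar}
For each $m_0\ge1$ there is a number $d$, independent of $v$, with the following property. If $u\in U(\OO((t)))$ has all its coordinates in $t^{-m_0}\OO[[t]]$, then
\[
u=P(1/t)\,j
\]
for a polar polynomial $P$ of degree at most $d$ and some $j\in U(\OO[[t]])$.
\end{proposition}

\begin{proof}
For $u'\in U_{i+1}$, the coordinates of $e_i(x)u'e_i(-x)\in U_{i+1}$ are polynomials in $x$ and the coordinates of $u'$. These polynomials do not depend on $v$ and have coefficients in $\OO$. Let $c\ge1$ bound their degrees. By induction on $i$ we construct factorizations
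\[
u=e_1(P_1(1/t))\cdots e_{i-1}(P_{i-1}(1/t))\,u_i\,j_i ,
\]
where $j_i\in U(\OO[[t]])$, and $u_i\in U_i(\OO((t)))$ has coordinates with poles of order at most $c^{i-1}m_0$.

Start with $u_1=u$ and $j_1=1$. Given $u_i$, write $u_i=e_i(x)u'$ with $u'\in U_{i+1}(\OO((t)))$. Split $x=P_i(1/t)+x^+$ with $P_i\in T\OO[T]$ and $x^+\in\OO[[t]]$. Put
\[
u_{i+1}=e_i(x^+)\,u'\,e_i(-x^+),\qquad j_{i+1}=e_i(x^+)\,j_i .
\]
Then $u_ij_i=e_i(P_i(1/t))\,u_{i+1}j_{i+1}$, and the bound on the poles is multiplied by at most $c$. Since $U_{r+1}=1$, we may take $d=c^{r}m_0$.
\end{proof}

Next we define the cells. For a point $\bar x$ of $X$ over the residue field $k_v$, let $I(\bar x)$ be the set of $\alpha$ with $\bar x\in D_\alpha$. The completed local ring of the integral model at $\bar x$ is $\OO[[t_1,\dots,t_n]]$. We choose the variables so that they include a local equation $t_\alpha$ of $D_\alpha$ for each $\alpha\in I(\bar x)$. They identify the points of $X(F_v)$ reducing to $\bar x$ with $\p^n$. On this set
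\begin{equation}\label{eq:disc}
H_v=\prod_{\alpha\in I(\bar x)}|t_\alpha|^{-\lambda_\alpha},\qquad
dx_v=\prod_{\alpha\in I(\bar x)}|t_\alpha|^{-\kappa_\alpha}\,dt_1\cdots dt_n .
\end{equation}

\begin{definition}
Let $m=(m_\alpha)_{\alpha\in I(\bar x)}$ be a tuple of positive integers. The \emph{cell} $C_{m,\bar x}$ is the set of points reducing to $\bar x$ with $\val t_\alpha=m_\alpha$ for all $\alpha\in I(\bar x)$. If $I(\bar x)=\{\alpha\}$ and $m_\alpha=1$, we call the cell \emph{simple} and denote it by $C_{1,\bar x}$.
\end{definition}

\begin{lemma}\label{lem:cells}
The cells partition $Y(F_v)$. The height $H_v$ is constant on each cell, and
\[
\int_{C_{m,\bar x}}H_v^{-s}\,dx_v=q^{-n+|I(\bar x)|}\prod_{\alpha\in I(\bar x)}(1-q^{-1})\,q^{-m_\alpha(1+s\lambda_\alpha-\kappa_\alpha)} .
\]
\end{lemma}

\begin{proof}
Every point has a reduction because the model is projective. It lies in $Y(F_v)$ exactly when no $t_\alpha$ vanishes on it. The rest follows from \eqref{eq:disc}.
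\end{proof}

A \emph{character} of $U$ will mean a homomorphism $\chi\colon U\to\Ga$ over $F$. If $\chi$ is trivial on $M$, it defines a regular function on $Y$ by $f_\chi(y_0u)=\chi(u)$.

\begin{theorem}[Polar Decomposition of Simple Cells]\label{thm:simple}
There is a number $d$, independent of $v$, such that every simple cell has a parametrization
\[
\OO^\times\times\p^{n-1}\longrightarrow C_{1,\bar x},\qquad (u,z)\longmapsto x(u,z),
\]
with the following properties.
\begin{enumerate}
\item The measure $dx_v$ is a constant multiple of $du\,dz$.
\item For each $z$ there is a polar polynomial $P_z$ of degree at most $d$ such that
\[
x(u,z)\in y_0\,P_z(u/\varpi)\,U(\OO)\qquad\text{for all }u\in\OO^\times .
\]
\item Let $\chi$ be a character that is trivial on $M$ and has coefficients in $\OO$. If $t_\alpha^{\,e}f_\chi$ is a unit at $\bar x$ for some $e\ge1$, then $\chi(P_z(1/\varpi))\notin\OO$.
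\end{enumerate}
\end{theorem}

\begin{proof}
Write the local coordinates as $(t,z)$ with $t=t_\alpha$. Let $x(u,z)$ be the point with $t=\varpi/u$. Inversion preserves the measure on $\OO^\times$, so (1) follows from \eqref{eq:disc}.

The coordinates of $\iota$ are regular on the integral model of $Y$. Their poles along the boundary have order at most some $m_0$ independent of $v$. Expand them at $\bar x$ and substitute a fixed $z\in\p^{n-1}$. We get an element $\iota_z\in U(\OO((t)))$ with coordinates in $t^{-m_0}\OO[[t]]$. Proposition~\ref{prop:polar} gives $\iota_z=P_z(1/t)\,j$. Substitution of $t=\varpi/u$ is a ring homomorphism $\OO((t))\to F_v$ that sends $\OO[[t]]$ into $\OO$. As $x=y_0\iota(x)$, this proves (2).

For (3), apply $\chi$ to the factorization:
\[
f_\chi(t,z)=\chi(P_z(1/t))+\chi(j),\qquad \chi(j)\in\OO[[t]] .
\]
So the polynomial $\chi(P_z(T))\in T\OO[T]$ has degree $e$ and unit leading coefficient. Its value at $1/\varpi$ has absolute value $q^e>1$.
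\end{proof}

\begin{remark}
The map $P_z$ need not be a one-parameter subgroup, and it varies with $v$, $\bar x$, and $z$. We therefore need an equidistribution theorem that is uniform over all polynomials of a given degree.
\end{remark}

\section{Polynomial orbits}\label{sec:orbits}

We first recall such a theorem for real nilmanifolds. Then we transfer it to polar polynomials at finitely many places.

\subsection{Real nilmanifolds}
Let $G$ be a connected, simply connected nilpotent Lie group with a lattice $\Gamma$. Give $\Gamma\backslash G$ its invariant probability measure. A \emph{horizontal character} is a continuous homomorphism $\eta\colon G\to\R$ with $\eta(\Gamma)\subset\Z$. We say that a sequence $g\colon\Z\to G$ has \emph{degree at most $d$} if it is a finite product of sequences $k\mapsto\exp(Q(k)\xi)$, with $\xi\in\operatorname{Lie}G$ and $Q$ a real polynomial of degree at most $d$. These sequences form a group.

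The following is a uniform version of Leibman's criterion \cite{Lei05}.

\begin{theorem}[Green--Tao]\label{thm:gt}
Let $\phi$ be a continuous function on $\Gamma\backslash G$, let $d\ge1$, and let $\delta>0$. There is a finite set of nonzero horizontal characters with the following property. Suppose $g$ has degree at most $d$, and $\eta\circ g$ is nonconstant modulo $\Z$ for each $\eta$ in this set. Then
\[
\limsup_{R\to\infty}\Big|\frac1R\sum_{k=1}^R\phi(g(k))-\int_{\Gamma\backslash G}\phi\,\Big|\le\delta .
\]
\end{theorem}

\begin{proof}
We deduce this from \cite[Theorem 2.9]{GT12}; inversion exchanges $\Gamma\backslash G$ and $G/\Gamma$. By uniform approximation we may assume that $\phi$ is Lipschitz. Let $G_0=G$, and for $i\ge1$ let $G_i$ be term number $\lceil i/d\rceil$ of the lower central series. This is a rational filtration with $G_d=G$. Each factor $\exp(Q(k)\xi)$ is a polynomial sequence for it. So is $g$, since polynomial sequences form a group \cite[Proposition 6.2]{GT12}.

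The cited theorem provides a finite set of nonzero horizontal characters and a constant $C$, both independent of $g$ and $R$, such that the following holds. If the average up to $R$ differs from the integral by more than $\delta$, then for some $\eta$ in the set
\[
\eta(g(k))=\sum_i\theta_i\binom ki\qquad\text{with}\quad \operatorname{dist}(\theta_i,\Z)\le CR^{-i}\quad\text{for all } i\ge1 .
\]
If this happens for infinitely many $R$, then one $\eta$ occurs infinitely often. For that $\eta$ we get $\theta_i\in\Z$ for $i\ge1$, so $\eta\circ g$ is constant modulo $\Z$.
\end{proof}

\subsection{Adelic nilmanifolds}
Write $[U]=U(F)\backslash U(\A)$, and define $[M]$ in the same way. A \emph{test function} is a continuous function $\phi$ on $[U]$ that is right invariant under a compact open subgroup $K=\prod_vK_v$ of $U(\A_f)$. It defines a bounded $K$-invariant function on $Y(\A)$ by
\begin{equation}\label{eq:period}
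\Phi(y_0g)=\int_{[M]}\phi(hg)\,dh .
\end{equation}

Put $\Gamma=U(F)\cap K$. Then $[U]/K=\Gamma\backslash U(F_\infty)$. Every horizontal character of this nilmanifold has the form
\begin{equation}\label{eq:horizontal}
\eta=\Tr_{F_\infty/\R}\circ\,\chi
\end{equation}
for a character $\chi$ of $U$. Indeed, $\eta$ is a real linear form on $U^{\mathrm{ab}}(F)\otimes_\Q\R$. It is rational on $U^{\mathrm{ab}}(F)$, because each element of $U(F)$ has a power in $\Gamma$. Now use the nondegeneracy of the trace form.

We call a place $v$ \emph{split} if $F_v=\Q_p$ for a prime $p=p_v$.

\begin{proposition}\label{prop:adelic}
Let $\phi$ be a test function, let $d\ge1$, and let $\delta>0$. There are a finite set $\E$ of nonzero characters of $U$, all trivial on $M$, and a number $p_0$ with the following property.

Let $\Sigma$ be a finite set of good split places over distinct primes $p_v>p_0$. For $v\in\Sigma$ let $P_v$ be a polar polynomial at $v$ of degree at most $d$. Assume that for each $\chi\in\E$ there is $v\in\Sigma$ with $\chi(P_v(1/p_v))\notin\OO_v$. Then, for every $g\in U(\A)$ whose components at $\Sigma$ are trivial,
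\[
\Big|\int_{\prod_{v\in\Sigma}\OO_v}\Phi\Big(y_0\,g\prod_{v\in\Sigma}P_v(u_v/p_v)\Big)\,du-\int_{[U]}\phi\,\Big|\le\delta .
\]
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:gt} to $\phi$ on $\Gamma\backslash U(F_\infty)$. By \eqref{eq:horizontal} we get a finite set $\E'$ of nonzero characters of $U$. Let $\E$ consist of those that are trivial on $M$. Choose $p_0$ so that $\chi(K_w)\subset\OO_w$ for all $\chi\in\E'$ and all places $w$ over primes greater than $p_0$.

\emph{Step 1: the integral is an average over $\Z$.} Choose $h\in M(F_\infty)$ such that $\Tr\chi'(h)$ is irrational for every nonzero character $\chi'$ of $M$. This excludes only countably many hypersurfaces. For fixed $x\in U(\A)$, the function $h'\mapsto\phi(h'x)$ is a test function on $[M]$. Apply Theorem~\ref{thm:gt} and \eqref{eq:horizontal} to $M$, with arbitrarily small $\delta$. It follows that the average of $\phi(h^kx)$ over any arithmetic progression of integers $k$ tends to $\Phi(y_0x)$.

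Write $g=g_\infty g_f$ and put
\[
Q(k)=g_f\prod_{v\in\Sigma}P_v(k/p_v)\in U(\A_f).
\]
The coset $Q(k)K$ depends only on $k$ modulo a product of powers of the primes $p_v$. Split the integers into residue classes and use the Chinese remainder theorem. The integral in the statement is then equal to
\begin{equation}\label{eq:average}
\lim_{R\to\infty}\frac1R\sum_{k=1}^R\phi\big(h^kg_\infty Q(k)\big).
\end{equation}

\emph{Step 2: passage to the archimedean places.} The coordinates of $Q(k)$ are polynomials in $k$ of degree at most $d$ with coefficients in $\A_f$. Since $F$ is dense in $\A_f$, we can approximate these coefficients by elements of $F$. Let $\gamma(k)\in U(F)$ be the resulting sequence. The ring $\widehat\Z$ is compact, so a close enough approximation satisfies
\begin{equation}\label{eq:approx}
\gamma(k)^{-1}Q(k)\in K\qquad\text{for all }k\in\Z .
\end{equation}
The function $\phi$ is left $U(F)$-invariant and right $K$-invariant. Hence the summand in \eqref{eq:average} equals $\phi(\tilde g(k))$, where
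\[
\tilde g(k)=\gamma(k)_\infty^{-1}\,h^k\,g_\infty\in U(F_\infty).
\]
This sequence has degree at most $d$.

\emph{Step 3: the horizontal characters.} Let $\chi\in\E'$ and $\eta=\Tr\circ\chi$. Put $\beta=\chi(\gamma(1))-\chi(\gamma(0))\in F$. Then
\[
\eta(\tilde g(1))-\eta(\tilde g(0))=\Tr\chi(h)-\Tr_{F/\Q}\beta .
\]
We show that this number is not an integer.
\begin{description}
\item[If $\chi$ is nontrivial on $M$] The number is irrational by the choice of $h$.
\item[If $\chi$ is trivial on $M$] Then $\chi(h)=0$. Take $v\in\Sigma$ with $\chi(P_v(1/p_v))\notin\OO_v$. By \eqref{eq:approx}, $\beta$ is not integral at $v$ and is integral at all other places over $p=p_v$. We have $F_v=\Q_p$ and $\Tr_{F/\Q}\beta=\sum_{w\mid p}\Tr_{F_w/\Q_p}\beta$. So the trace is not in $\Z_p$.
\end{description}
Theorem~\ref{thm:gt} now shows that \eqref{eq:average} is within $\delta$ of $\int\phi$.
\end{proof}

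\section{Counting rational points}\label{sec:counting}

We keep the model $X$ and the height $H$ of type $(\lambda_\alpha)$. Put
\[
a=\max_{\alpha\in I}\frac{\kappa_\alpha}{\lambda_\alpha},\qquad A=\{\alpha\in I\mid\kappa_\alpha=a\lambda_\alpha\},\qquad b=|A| .
\]
By Lemma~\ref{lem:picard} we have $a>0$. If $H$ comes from a line bundle $L$, the same lemma gives $a=a(L)$ and $b=b(L)$.

\begin{definition}
The height $H$ is \emph{rigid} if every nonconstant regular function on $Y$ has a pole along $D_\alpha$ for some $\alpha\in A$.
\end{definition}

We will compare $N(B)=N(Y,H,B)$ with the volume
\[
V(B)=\vol\{x\in Y(\A)\mid H(x)\le B\}.
\]
Let $\mu_B$ be the restriction of $dx$ to this set, divided by $V(B)$. Define
\[
Z_v(s)=\int_{Y(F_v)}H_v^{-s}\,dx_v,\qquad Z(s)=\prod_vZ_v(s),\qquad \tau_v=\frac{H_v^{-a}\,dx_v}{Z_v(a)} .
\]
Let $F_\alpha$ be the field of constants of $D_\alpha$. Let $\nu_{\alpha,v}$ be the number of places of $F_\alpha$ of residue degree one over $v$. By the Lang--Weil estimate,
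\begin{equation}\label{eq:langweil}
\#\{\bar x\in X(k_v)\mid I(\bar x)=\{\alpha\}\}=\nu_{\alpha,v}\,q_v^{n-1}+O(q_v^{n-3/2}).
\end{equation}

\begin{lemma}\label{lem:volume}
The limit $\Theta=\lim_{s\to a}(s-a)^bZ(s)$ exists and is positive, and
\[
V(B)\sim\frac{\Theta}{a\,(b-1)!}\,B^a(\log B)^{b-1}.
\]
Moreover, given measurable sets $E_v\subset Y(F_v)$ at finitely many places,
\[
\lim_{B\to\infty}\mu_B\{x\mid x_v\in E_v\text{ at each of these places}\}=\prod_v\tau_v(E_v).
\]
\end{lemma}

\begin{proof}
Put $z_\alpha=s\lambda_\alpha-\kappa_\alpha$. We work in the open half-plane where $\re z_\alpha>-1/4$ for all $\alpha$. It contains the closed half-plane $\re s\ge a$. Each $Z_v$ converges absolutely and is holomorphic there. Indeed, $X(F_v)$ is compact, and in local coordinates the integrand is $O(\prod|t_\alpha|^{\re z_\alpha})$.

For good $v$, sum the formula of Lemma~\ref{lem:cells} over all cells. The $q_v^n$ points with $I(\bar x)=\emptyset$ contribute $1$. There are $O(q_v^{n-i})$ points with $|I(\bar x)|=i$, so those with $i\ge2$ contribute $O(q_v^{-3/2})$. Using \eqref{eq:langweil} for the remaining points, we get
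\begin{equation}\label{eq:euler}
Z_v(s)=1+\sum_{\alpha\in I}\nu_{\alpha,v}\,q_v^{-1-z_\alpha}+O(q_v^{-5/4}).
\end{equation}
For $\alpha\notin A$ we have $z_\alpha>0$ at $s=a$. Therefore
\begin{equation}\label{eq:zeta}
Z(s)=G(s)\prod_{\alpha\in A}\zeta_{F_\alpha}\big(1+\lambda_\alpha(s-a)\big),
\end{equation}
where the Euler product $G$ converges absolutely and locally uniformly for $\re s>a-\varepsilon$, for some $\varepsilon>0$. Its factors are positive at $a$, so $G(a)>0$.

Thus $Z(s)=\int t^{-s}\,dV(t)$ converges for $\re s>a$, and $(s-a)^bZ(s)$ is holomorphic on $\re s>a-\varepsilon$ with value $\Theta>0$ at $a$. Under these hypotheses Delange's Tauberian theorem \cite{Del54} gives the stated asymptotic for $V$.

The last claim is trivial if some $E_v$ has measure zero. Otherwise restrict the corresponding local integrals to $E_v$ and repeat the argument. This multiplies $\Theta$ by $\prod_v\tau_v(E_v)$.
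\end{proof}

The next proposition is the main step.

\begin{proposition}\label{prop:equi}
Suppose that $H$ is rigid. Then for every test function $\phi$,
\[
\lim_{B\to\infty}\int_{Y(\A)}\Phi\,d\mu_B=\int_{[U]}\phi .
\]
\end{proposition}

\begin{proof}
Assume $|\phi|\le1$ and fix $\delta>0$. Take $d$ from Theorem~\ref{thm:simple}, and then $\E$ and $p_0$ from Proposition~\ref{prop:adelic}. For $\chi\in\E$ the function $f_\chi$ is nonconstant. Write
\begin{equation}\label{eq:divisor}
\dv f_\chi=W_\chi-\sum_{\alpha\in I}e_\alpha(\chi)D_\alpha ,
\end{equation}
where $W_\chi$ is effective and contains no boundary component. By rigidity, for each $\chi\in\E$ there is $\alpha\in A$ with $e_\alpha(\chi)\ge1$.

Increase $p_0$ so that $p_0>1/\delta$ and the following holds for every place $v$ over a prime greater than $p_0$. The place is good, $K_v=U(\OO_v)$, each $\chi\in\E$ has coefficients in $\OO_v$, and \eqref{eq:divisor} holds on the model over $\OO_v$.

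\emph{Step 1: most points lie in simple cells.} Let $\alpha\in A$, and let $v$ be a split place with $p_v>p_0$. Let $C_{\alpha,v}$ be the union of the simple cells $C_{1,\bar x}$ such that $I(\bar x)=\{\alpha\}$ and $\bar x$ lies on none of the $W_\chi$. The last condition removes $O(p_v^{n-2})$ points $\bar x$. By Lemma~\ref{lem:cells}, \eqref{eq:langweil}, and \eqref{eq:euler},
\[
\tau_v(C_{\alpha,v})=\frac{\nu_{\alpha,v}}{p_v}+O(p_v^{-3/2}).
\]
The sum of these numbers over split $v$ diverges, because $\zeta_{F_\alpha}$ has a pole at $1$. So we can choose finite sets $\Sigma_\alpha$ of such places, for $\alpha\in A$, that lie over pairwise disjoint sets of primes and satisfy
\[
\prod_{v\in\Sigma_\alpha}\big(1-\tau_v(C_{\alpha,v})\big)<\delta .
\]
These sets do not depend on $B$. Call $x\in Y(\A)$ \emph{typical} if for each $\alpha\in A$ there is $v\in\Sigma_\alpha$ with $x_v\in C_{\alpha,v}$. By Lemma~\ref{lem:volume}, for large $B$ the other points have $\mu_B$-measure at most $b\delta$.

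\emph{Step 2: reduction to polar polynomials.} Order each $\Sigma_\alpha$. For typical $x$, let $v_\alpha$ be the first place $v\in\Sigma_\alpha$ with $x_v\in C_{\alpha,v}$. Partition the typical points according to the places $v_\alpha$ and the simple cells containing the components $x_{v_\alpha}$.

Fix one part, and put $\Sigma=\{v_\alpha\mid\alpha\in A\}$. The local heights at $\Sigma$ are constant on it. Its intersection with $\{H\le B\}$ is therefore a product
\[
E\times\prod_{v\in\Sigma}C_{1,\bar x_v},
\]
where $E$ is a set of adelic points away from $\Sigma$. Parametrize each cell by $(u_v,z_v)$ as in Theorem~\ref{thm:simple}, with $\varpi=p_v$. Fix the parameters $z_v$ and a point $y_0g$ of $E$, and extend $g$ by $1$ at $\Sigma$. By parts (1) and (2) of that theorem, the average of $\Phi$ over the remaining variables is the average of
\begin{equation}\label{eq:fiber}
\Phi\Big(y_0\,g\prod_{v\in\Sigma}P_{z_v}(u_v/p_v)\Big)
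\end{equation}
over $(u_v)\in\prod_{v\in\Sigma}\OO_v^\times$.

\emph{Step 3: averaging.} The set $\prod\OO_v^\times$ has measure at least $1-b\delta$ in $\prod\OO_v$. So passing to the larger set changes the average of \eqref{eq:fiber} by at most $2b\delta$.

Given $\chi\in\E$, choose $\alpha\in A$ with $e_\alpha(\chi)\ge1$ and put $v=v_\alpha$. Since $\bar x_v\notin W_\chi$, the function $t_\alpha^{e_\alpha(\chi)}f_\chi$ is a unit at $\bar x_v$. Part (3) of Theorem~\ref{thm:simple} gives $\chi(P_{z_v}(1/p_v))\notin\OO_v$. Thus Proposition~\ref{prop:adelic} applies, and the average over $\prod\OO_v$ is within $\delta$ of $\int\phi$.

These bounds are uniform in $g$, in the $z_v$, and in the part. Integrating them and adding the points that are not typical, we get for large $B$
\[
\Big|\int\Phi\,d\mu_B-\int\phi\,\Big|\le\delta+2b\delta+2b\delta .
\]
As $\delta$ is arbitrary, the proposition follows.
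\end{proof}

\begin{theorem}[Points and Volume]\label{thm:rigid}
For every height $H$ we have $N(B)=O\big(B^a(\log B)^{b-1}\big)$. If $H$ is rigid, then
\[
N(B)\sim V(B)\sim\frac{\Theta}{a\,(b-1)!}\,B^a(\log B)^{b-1}.
\]
\end{theorem}

\begin{proof}
For $g\in[U]$ put $N_B(g)=\#\{y\in Y(F)\mid H(yg)\le B\}$. Since $Y(F)=M(F)\backslash U(F)$, unfolding gives, for any test function $\phi\ge0$,
\begin{equation}\label{eq:unfold}
\int_{[U]}N_B\,\phi=\int_{M(F)\backslash U(\A)}\mathbf 1_{H(y_0g)\le B}\,\phi(g)\,dg=V(B)\int\Phi\,d\mu_B .
\end{equation}

Fix $\varepsilon>0$ and take $\Omega=\Omega_\infty\times K$ from Lemma~\ref{lem:invariance}. Choose a test function $\phi\ge0$ with integral $1$ that is supported in the image of $\Omega$. On its support,
\[
N_{e^{-\varepsilon}B}(g)\le N(B)\le N_{e^{\varepsilon}B}(g).
\]
Integrate against $\phi$ and use \eqref{eq:unfold}:
\[
V(e^{-\varepsilon}B)\int\Phi\,d\mu_{e^{-\varepsilon}B}\ \le\ N(B)\ \le\ V(e^{\varepsilon}B)\int\Phi\,d\mu_{e^{\varepsilon}B}.
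\]
Since $\Phi$ is bounded, Lemma~\ref{lem:volume} gives the upper bound. If $H$ is rigid, both integrals tend to $1$ by Proposition~\ref{prop:equi}. All limit points of $N(B)/V(B)$ then lie between $e^{-a\varepsilon}$ and $e^{a\varepsilon}$. Let $\varepsilon\to0$.
\end{proof}

\begin{theorem}[Manin--Peyre Formula]\label{thm:peyre}
Let $X_0$ be a smooth compactification of $Y$, and let $H$ be the height of any adelic metric on $-K_{X_0}$. Then
\[
N(Y,H,B)\sim c_{\mathrm{Peyre}}\,B(\log B)^{\operatorname{rk}\Pic X_0-1}.
\]
\end{theorem}

\begin{proof}
Choose a model $X\to X_0$. By Lemma~\ref{lem:picard}, the pullback $\sum\lambda_\alpha D_\alpha$ of $-K_{X_0}$ has all $\lambda_\alpha>0$. The divisor $\sum(\lambda_\alpha-\kappa_\alpha)D_\alpha$ is the ramification divisor of $X\to X_0$. It is effective, and its components are exactly the exceptional divisors. So $a=1$, the set $A$ indexes the boundary components of $X_0$, and $b=\operatorname{rk}\Pic X_0$. A function without poles on $X_0$ is constant, so $H$ is rigid. Theorem~\ref{thm:rigid} gives the formula with the constant $\Theta/(b-1)!$.

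It remains to identify this with Peyre's constant $\alpha(X_0)\beta(X_0)\tau(X_0)$ of \cite{Pey95,BT98b}. The effective cone is generated by a basis of $\Pic X_0$, so
\[
\alpha(X_0)=\frac1{(b-1)!}\prod_{\alpha\in A}\kappa_\alpha^{-1}.
\]
The geometric Picard group is the permutation module on the geometric boundary components. Hence its first Galois cohomology has order $\beta(X_0)=1$, and its Artin $L$-function is $L(s)=\prod_{\alpha\in A}\zeta_{F_\alpha}(s)$. The local Tamagawa volume of $X_0(F_v)$ is $Z_v(1)$. Weak approximation holds because $X_0$ is rational. Setting $L_v=1$ at archimedean places, we obtain
\[
\tau(X_0)=\lim_{s\to1}(s-1)^bL(s)\cdot\prod_v\frac{Z_v(1)}{L_v(1)} .
\]
By \eqref{eq:zeta} this equals $\Theta\prod_{\alpha\in A}\kappa_\alpha$, as required.
\end{proof}

\subsection{Other line bundles}
A height that is not rigid becomes rigid on the fibers of a map to a smaller orbit. Let $\mathcal R\subset F[Y]$ be the ring of functions with no pole along any $D_\alpha$ with $\alpha\in A$.

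\begin{lemma}\label{lem:fibration}
There are $f_1,\dots,f_l\in\mathcal R$ such that $\pi=(f_1,\dots,f_l)$ has the following property. For each $z\in\pi(Y(F))$, the fiber $Y_z$ is an orbit of positive dimension of a unipotent group. The restriction of $H$ to $Y_z$ is a rigid height with the same invariants $a$ and $b$.
\end{lemma}

\begin{proof}
The ring $\mathcal R$ is the increasing union of the finite-dimensional $U$-modules
\[
\mathcal V_k=H^0\Big(X,\ k\sum_{\alpha\notin A}D_\alpha\Big).
\]
Evaluation gives equivariant maps $Y\to\mathcal V_k^*$. The stabilizers of the images of $y_0$ decrease with $k$, so they equal a fixed group $M'$ for large $k$. Fix such a $k$ and a basis $f_1,\dots,f_l$ of $\mathcal V_k$. The image $Y'=\pi(Y)$ is isomorphic to $M'\backslash U$. It is closed in $\mathcal V_k^*$, as is any orbit of a unipotent group on an affine variety \cite{Ros61}. By the choice of $k$, every element of $\mathcal R$ is constant on the fibers of $\pi$.

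Resolve the closure of the graph of $\pi$. This gives a model $\widetilde X\to X$ on which $\pi$ extends to an equivariant morphism to the projective closure of $Y'$. The height $H$ is also a height for $\widetilde X$. The divisor $\sum(a\lambda_\alpha-\kappa_\alpha)D_\alpha$ is replaced by its pullback plus the ramification divisor. Hence $a$ is unchanged, and the new set $A$ consists of the strict transforms of the old components. So $b$ and $\mathcal R$ are unchanged too, and we may assume $X=\widetilde X$.

Let $X_z$ be the fiber of $X$ over $z$. The stabilizer of $z$ acts on $X_z$ and is transitive on $Y_z$. A section of the orbit map $U\to Y'$ at $z$ gives an isomorphism over $F$
\[
\pi^{-1}(Y')\cong X_z\times Y' .
\]
It identifies $Y$ with $Y_z\times Y'$, and $D_\alpha\cap\pi^{-1}(Y')$ with $(D_\alpha\cap X_z)\times Y'$. Thus $X_z$ is a model of $Y_z$, whose boundary components are the nonempty sets $D_\alpha\cap X_z$. They carry the same numbers $\lambda_\alpha$. They also carry the same numbers $\kappa_\alpha$, since $K_{X_z}=K_X|_{X_z}$.

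For $\alpha\in A$ the functions $f_i$ are regular at the generic point of $D_\alpha$. This point therefore maps into the closed subset $Y'$ of $\mathcal V_k^*$, and $D_\alpha\cap X_z$ is nonempty. So $Y_z$ has positive dimension and the same $a$ and $b$. Finally, suppose $f\in F[Y_z]$ has no pole along these components. Then $f\otimes1\in F[Y_z\times Y']$ lies in $\mathcal R$, so $f$ is constant.
\end{proof}

\begin{theorem}[Batyrev--Manin Formula]\label{thm:general}
Let $X_0$ be any compactification of $Y$, and let $H$ be the height of an adelically metrized big line bundle $L$ on $X_0$. Then
\[
N(Y,H,B)\sim c\,B^{a(L)}(\log B)^{b(L)-1},\qquad c=\sum_{z\in\pi(Y(F))}c_z .
\]
Here $c_z>0$ is the constant of Theorem~\ref{thm:rigid} for the fiber $Y_z$, and the series converges.
\end{theorem}

\begin{proof}
Pull $L$ back to a model $X$. By Lemma~\ref{lem:picard}, $H$ has a type with all $\lambda_\alpha>0$. By Lemma~\ref{lem:fibration} and Theorem~\ref{thm:rigid}, each fiber contributes $(c_z+o(1))B^a(\log B)^{b-1}$. We must bound the total contribution of the distant fibers.

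Let $h(z)=\prod_v\max(1,|z_1|_v,\dots,|z_l|_v)$ be the usual height. For some $k\ge1$, the functions $1,f_1,\dots,f_l$ are sections of $k\sum_{\alpha\notin A}D_\alpha$. Hence there is a constant $C$ with
\[
h(\pi(y))\le C\prod_{\alpha\notin A}H_\alpha(y)^k\qquad\text{for all }y\in Y(F).
\]
Fix $\varepsilon>0$ so small that $H'=H\prod_{\alpha\notin A}H_\alpha^{-k\varepsilon}$ is a height with the same $a$ and $A$. If $H(y)\le B$ and $h(\pi(y))>R$, then $H'(y)\le(C/R)^\varepsilon B$. The upper bound of Theorem~\ref{thm:rigid}, applied to $H'$, gives
\[
\limsup_{B\to\infty}\frac{\#\{y\in Y(F)\mid H(y)\le B,\ h(\pi(y))>R\}}{B^a(\log B)^{b-1}}=O(R^{-a\varepsilon}).
\]
Only finitely many $z$ satisfy $h(z)\le R$. So every limit point of $N(B)/\big(B^a(\log B)^{b-1}\big)$ lies between $\sum_{h(z)\le R}c_z$ and $\sum_{h(z)\le R}c_z+O(R^{-a\varepsilon})$. In particular the partial sums are bounded. Let $R\to\infty$.
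\end{proof}

\section{Examples}\label{sec:examples}

We begin with a case where the answer is known and the polar polynomials can be written down.

\begin{example}
Let $U$ be the Heisenberg group, with multiplication
\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+xy').
\]
Embed it in $\PP^2\times\PP^2$ by $([1:x:z],[1:y:xy-z])$. The closure is the flag variety of $\mathrm{SL}_3$, and right translations extend to it. The local height $\max(1,|x|,|z|)$ is right invariant under $U(\OO)$. It is not left invariant, since a left translation adds a multiple of $y$ to $z$.

There are two boundary components. The following arcs are transversal to them:
\[
(1/t,\,y,\,y/t+z)=(1/t,0,0)(0,y,z),\qquad (x,\,1/t,\,z)=(0,1/t,0)(x,0,z).
\]
The polar polynomials are the two simple root subgroups, and the pole of the third coordinate in the first arc is absorbed by the factorization. Neither subgroup detects all characters of $U$. This is why Proposition~\ref{prop:equi} uses a separate prime for each component. Theorem~\ref{thm:peyre} gives $cB\log B$, in agreement with \cite{FMT89}.
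\end{example}

\begin{example}
Start with the full flag variety of a split semisimple group of rank $l$. Blow up a smooth irreducible $U$-stable subvariety of codimension at least two, and repeat this until $k$ blow-ups have been made. Theorem~\ref{thm:peyre} gives $c_{\mathrm{Peyre}}B(\log B)^{l+k-1}$ on the open cell. Similarly, the Bott--Samelson variety of a reduced word of length $k$ has Picard rank $k$, and the count on its open cell is $c_{\mathrm{Peyre}}B(\log B)^{k-1}$.
\end{example}

Now let $U$ be a maximal unipotent subgroup of a split simply connected semisimple group over $F$. Let $\rho$ be the half-sum of the positive roots. Let $V_\mu$ be the irreducible representation of highest weight $\mu$. Take a Weyl group element $w\ne1$ of minimal length among those sending $\mu$ to $w\mu$. The Schubert cell $Y_w\subset\PP(V_\mu)$ is the $U$-orbit of the line of weight $w\mu$. Put $\Delta_w=\{\beta>0\mid w\beta<0\}$.

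\begin{theorem}\label{thm:schubert}
Let $H$ be the height of any adelic metric on $\OO(1)$ over $\PP(V_\mu)$. Then $N(Y_w,H,B)\sim cB^a(\log B)^{b-1}$ with $c>0$, where
\[
a=\max_{\beta\in\Delta_w}\frac{1+\langle\rho,\beta^\vee\rangle}{\langle\mu,\beta^\vee\rangle}
\]
and $b$ is the number of roots at which the maximum is attained.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:general} applies to the closure of $Y_w$, so it is enough to find $a$ and $b$. The coordinate of weight $w\mu$ is a $U$-invariant section of $\OO(1)$ on this closure. With it, for almost all $v$ the integral $Z_v(s)$ is the Gindikin--Karpelevich integral \cite{Lan71}:
\[
Z_v(s)=\prod_{\beta\in\Delta_w}\frac{1-q_v^{-1-\langle s\mu-\rho,\beta^\vee\rangle}}{1-q_v^{-\langle s\mu-\rho,\beta^\vee\rangle}} .
\]
By minimality of $w$ we have $\langle\mu,\beta^\vee\rangle>0$ on $\Delta_w$. The product over these $v$ is a product of quotients of partial Dedekind zeta functions. Its rightmost pole has the stated position and order. Compare with \eqref{eq:zeta}.
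\end{proof}

\begin{example}
In a Grassmannian with the Pl\"ucker height, $\Delta_w$ is the set of boxes of a Young diagram. The root in row $i$ and column $j$ has $\langle\mu,\beta^\vee\rangle=1$ and $\langle\rho,\beta^\vee\rangle=i+j-1$. So $a$ is the largest value of $i+j$, and $b$ is the number of boxes on the last antidiagonal.

The full $k\times(m-k)$ rectangle gives the classical growth $B^m$ for $k$-planes in $F^m$. The diagram $(2,1)$ gives $B^3\log B$. This is the known order of growth for the corresponding Schubert variety, the quadric cone $x_1x_2=x_3x_4$ in $\PP^4$. The staircase $(k,k-1,\dots,1)$ gives $B^{k+1}(\log B)^{k-1}$.
\end{example}

\appendix
\section{Unipotent orbits, models, and heights}\label{sec:appendix}

This appendix fixes notation and recalls standard facts. For vector groups they can be found in \cite{CLT02}.

\subsection{Unipotent groups and their orbits}
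Let $\A=F_\infty\times\A_f$ be the adeles of $F$. Absolute values are normalized so that the product formula holds. For a finite place $v$, we write $\OO_v$ for the ring of integers and $k_v$ for the residue field, of order $q_v$.

Choose a basis $\xi_1,\dots,\xi_r$ of $\operatorname{Lie}U$ such that $\xi_i,\dots,\xi_r$ span an ideal for each $i$. Let $U_i$ be the corresponding normal subgroup, and put $e_i(x)=\exp(x\xi_i)$. The map $(x_i)\mapsto e_1(x_1)\cdots e_r(x_r)$ is an isomorphism from affine space to $U$. We call the $x_i$ the coordinates of an element.

The orbit $Y=M\backslash U$ is isomorphic to an affine space of dimension $n\ge1$. The map $u\mapsto y_0u$ has a regular section $\iota\colon Y\to U$ over $F$. Hence $Y(R)=M(R)\backslash U(R)$ for every $F$-algebra $R$.

\subsection{Measures}
There is a $U$-invariant volume form $\omega$ on $Y$. Give each $F_v$ its self-dual measure for the standard additive character, and put $dx_v=|\omega|_v$ and $dx=\prod_vdx_v$. The same construction gives the Tamagawa measures on $U(\A)$ and $M(\A)$, and $dx$ is their quotient. The spaces $[U]$ and $[M]$ are compact of volume $1$; see \cite{Wei82}.

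The group $U(F)$ is dense in $U(\A_f)$. So for a compact open subgroup $K$ we have $[U]/K=\Gamma\backslash U(F_\infty)$, where $\Gamma=U(F)\cap K$ is a lattice. The invariant probability measures on the two sides agree.

\subsection{Models}
Since $Y$ is affine, its complement in a smooth compactification $X$ is a divisor. We denote its irreducible components over $F$ by $D_\alpha$, $\alpha\in I$. They are $U$-stable because $U$ is connected. Write $\dv\omega=-\sum\kappa_\alpha D_\alpha$.

We call $X$ a \emph{model} if the $D_\alpha$ are smooth and have normal crossings. Every compactification is dominated by a model through an equivariant morphism that is an isomorphism over $Y$. This follows from functorial resolution of singularities \cite[Chapter 3]{Kol07}.

\begin{lemma}\label{lem:picard}
Let $X$ be a smooth compactification of $Y$. The $D_\alpha$ form a basis of $\Pic X$ and generate the effective cone. If $\sum\lambda_\alpha D_\alpha$ is big, then all $\lambda_\alpha>0$. Moreover, all $\kappa_\alpha\ge1$.
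\end{lemma}

\begin{proof}
Affine space has trivial Picard group and only constant units, so the $D_\alpha$ form a basis. The sections of $\sum\lambda_\alpha D_\alpha$ form a finite-dimensional $U$-submodule of $F[Y]$. If it is nonzero, it contains a nonzero invariant function. That function is constant, so all $\lambda_\alpha\ge0$. If $L$ is big, then $kL-\sum D_\alpha$ is effective for some $k\ge1$, so all coefficients of $L$ are positive.

Choose $n$ elements of $\operatorname{Lie}U$ whose vector fields span the tangent space at $y_0$. Their wedge product is a nonzero section of $-K_X$. It vanishes along each $D_\alpha$, because the fields are tangent to $D_\alpha$. Thus $\sum(\kappa_\alpha-1)D_\alpha$ is an effective class.
\end{proof}

\subsection{Heights and good places}
An \emph{adelic metric} on a line bundle is a family of continuous $v$-adic metrics that comes from one integral model at almost all places. Let $X$ be a model. Fix an adelic metric on each $\OO(D_\alpha)$, and let $s_\alpha$ be the canonical section. Put $H_{\alpha,v}=\|s_\alpha\|_v^{-1}$ and $H_\alpha=\prod_vH_{\alpha,v}$.

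Given real numbers $\lambda_\alpha>0$, a \emph{height of type $(\lambda_\alpha)$} is a function on $Y(\A)$ of the form
\[
H=\prod_vH_v,\qquad H_v=\vartheta_v\prod_{\alpha\in I}H_{\alpha,v}^{\lambda_\alpha},
\]
where $\vartheta_v$ is continuous and positive on $X(F_v)$, and $\vartheta_v=1$ for almost all $v$. Such a function is bounded below by a positive constant. By Lemma~\ref{lem:picard}, the height of an adelically metrized big line bundle agrees on $Y(F)$ with a function of this form.

After removing finitely many places, including the archimedean ones, the following conditions hold. We call the remaining places \emph{good}.
\begin{itemize}
\item $X$ has a smooth projective integral model on which $\sum D_\alpha$ has relative strict normal crossings and $\dv\omega=-\sum\kappa_\alpha D_\alpha$.
\item The group law, the action on $X$ and on each $D_\alpha$, the section $\iota$, and the isomorphism of $Y$ with affine space extend to the integral models.
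\item The metrics come from this model, $\vartheta_v=1$, and $\OO_v$ has volume $1$.
\end{itemize}

\begin{lemma}\label{lem:invariance}
For each $\varepsilon>0$ there are a neighborhood $\Omega_\infty$ of $1$ in $U(F_\infty)$ and a compact open subgroup $K=\prod_vK_v$ such that
\[
e^{-\varepsilon}H(x)\le H(xg)\le e^{\varepsilon}H(x)\qquad\text{for all }x\in Y(\A),\ g\in\Omega_\infty\times K .
\]
\end{lemma}

\begin{proof}
At a good place, $U(\OO_v)$ acts on the integral model and preserves each $D_\alpha$. So it preserves $H_v$. Consider one of the finitely many other places. The action of $U$ lifts to $\OO(D_\alpha)$ and fixes $s_\alpha$. Therefore $H_v(xg)/H_v(x)$ extends to a continuous positive function on $X(F_v)\times U(F_v)$. It equals $1$ at $g=1$. Since $X(F_v)$ is compact, it tends to $1$ uniformly in $x$ as $g\to1$.
\end{proof}

\end{document}
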